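\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}

\title{Single Pass $(1+\eps)$-Approximation of Euclidean Minimum-Weight Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a dynamic geometric stream, points of a grid of side $\Delta$ in $\R^d$ are inserted and deleted, and one wants to estimate the cost of an optimization problem on the points that remain. A basic example is minimum-weight perfect matching. Indyk (2004) gave a one-pass $O(\log\Delta)$-approximation for fixed $d$. Several other problems in his paper now have streaming approximation schemes, but to our knowledge no constant factor was known for matching in $\Delta^{o(1)}$ space, even in the plane. We give a one-pass $(1+\eps)$-approximation in every fixed dimension, using $\exp((\eps^{-1}\log\log\Delta)^{O(1)})$ bits. The sketch is linear over $\F_2$. It resembles an approach of Jiang et al.\ from low rank approximation: sample distorted columns of an entrywise-transformed matrix, and use an offline algorithm that tolerates the distortion. Our offline algorithm is a new local search that needs very few rounds of sampling. We also give an algorithm for matching with outliers.
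\end{abstract}

\section{Introduction}

Large point sets often change over time and cannot be stored. In the \emph{dynamic geometric streaming model} of Indyk~\cite{indyk}, a multiset $P\subseteq\{0,\dots,\Delta-1\}^d$ is presented as a sequence of insertions and deletions. An algorithm reads the sequence once and keeps a short summary. We study the case where $|P|$ is even and the goal is to estimate the least total Euclidean length of a perfect matching of $P$. Any two points may be matched.

Indyk gave algorithms for minimum spanning tree, $k$-median, facility location, matching and bichromatic matching. For the first three, $(1+\eps)$-approximations in small space were later found~\cite{fis,fs,clms}, the last of these in the plane. For planar bichromatic matching, Andoni et al.~\cite{abiw} obtained a factor $O(1/\alpha)$ in space about $\Delta^{\alpha}$. Czumaj et al.~\cite{cjkv} review this area. For ordinary matching we know of no improvement on Indyk's factor $O(\log\Delta)$ in subpolynomial space.

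His estimate is the total side length of the cells of a randomly shifted quadtree that hold an odd number of points. It loses a logarithm because an edge is charged at every larger scale. The scales are hard to separate. A long chain of tiny matched pairs can serve as a cheap augmenting path, so the right decision at a coarse scale depends on much finer ones. Estimating these dependencies recursively multiplies the number of samples at each level.

This leads to the question: \emph{can the cost of a minimum-weight matching be approximated within a constant factor, or within $1+\eps$, in one pass and $\Delta^{o(1)}$ space?}

\subsection{Our Contributions}

We answer both parts positively. For every fixed $d$, Theorem~\ref{thm:main} gives a one-pass $(1+\eps)$-approximation using
\[
\exp\big((\eps^{-1}\log\log\Delta)^{O(1)}\big)
\]
bits. For fixed $\eps$ this bound is quasi-polylogarithmic in $\Delta$. We do not reach polylogarithmic space, and leave that open. Space here means the number of bits in the state. The algorithm is non-uniform, and we make no claim about the resources needed to evaluate its update and output functions.

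Our sketch has a parallel in the work of Jiang, Li, Sun, Wang and Woodruff~\cite{jlsww}. They need columns of an entrywise-transformed matrix $f(A)$, sampled by weight. Exact columns cannot be obtained in one pass, so they recover noisy ones by subsampling and hashing, and prove that low rank approximation tolerates the noise. For us a column lists the point counts in all subcells of a quadtree cell, and $f(a)=a\bmod 2$. We recover \emph{thinned} columns, in which almost all entries are erased. Like them, we use subsampling and hashing.

Most of the work goes into a matching algorithm that tolerates thinning. A thinned column supports only a few nested rounds of sampling. We show that an improving cycle can be traced by repeatedly choosing a random midpoint on the current solution, with only $(\eps^{-1}\log\log\Delta)^{O(1)}$ real decisions along each branch of the recursion. The places for these decisions are found by optimal stopping.

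Several other tools are borrowed. Random shifts and patching are due to Arora~\cite{arora}, and Lemma~\ref{lem:patch} uses the sparsity-sensitive charging of Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{knw}. Splitting at dense regions appears in~\cite{bgk}. Sampling down a tree appears in~\cite{ako}, and simulating local rounds by queries in~\cite{pr}. Goldberg and Chen~\cite{gc} showed that optimal stopping needs few levels of nested simulation. Our version of this fact uses exponential-weights policy updates~\cite{aklm} and the performance difference identity~\cite{kl}.

Finally, in Section~\ref{sec:outliers} we apply the sketch to matchings that may leave some points unmatched.

\section{Preliminaries}

\paragraph{Notation.} The dimension $d\ge2$ is fixed, and hidden constants depend only on $d$. We assume that $\Delta\ge2$ and $1/\eps$ are powers of two and that $\eps$ is below a small constant. Put
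\[
L=\log_2\Delta+3,\qquad \theta=\eps^{-d}\log_2L.
\]
A quantity is \emph{moderate} if it is at most $\exp(\theta^{O(1)})$. We write $B(w,s)$ for the ball of radius $s$ about $w$.

\paragraph{Matchings and Chains.} A \emph{chain} $y$ is a finite union of segments, and $|y|$ is its length. Chains and point sets are added by symmetric difference. The boundary $\partial y$ is the set of points of odd degree. For a point set $x$ of even size, $\|x\|$ is the least length of a chain with boundary $x$. By shortcutting, this is the cost of a minimum-weight matching of $x$. From now on $x$ is the set of points of odd multiplicity in $P$, so the desired value is $\OPT=\|x\|$. An even subset of the vertices of a tree can be matched at cost at most the length of the tree.

\paragraph{Quadtrees.} We translate the input by a uniform real vector in $[0,\Delta)^d$. \emph{Cells} are the dyadic subcubes of $[0,2\Delta)^d$ of side at least $1$, and $\ell(c)$ is the side of $c$. A cell is \emph{odd} if it contains an odd number of points of $x$. Let
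\[
\mu(C)=\sum_{c\subseteq C,\ c\text{ odd}}\ell(c),
\]
and let $\mu$ be this value at the root. The \emph{density} of a function $g$ on cells is $\max_C\sum_{c\subseteq C}|g(c)|/\ell(C)$. The density of a chain $y$ is $\max_C|y\cap C|/\ell(C)$. We also use auxiliary quadtrees with fresh real shifts, whose cubes we call \emph{boxes}.

\paragraph{Useful Inequalities.} The first is the one-dimensional case of Dorronsoro's theorem~\cite{dor}; see also Jones~\cite{jones}. Here $3J$ is the interval concentric with $J$ and three times as long.

\begin{lemma}[Dorronsoro]\label{lem:dor}
If $\gamma:\R\to\R^d$ is Lipschitz and $\gamma'\in L^2$, then
\[
\sum_{J\text{ dyadic}}\frac1{|J|}\inf_{a\text{ affine}}\sup_{3J}|\gamma-a|^2=O(\|\gamma'\|_2^2).
\]
\end{lemma}

The next two are proved in Appendix~\ref{app:ineq}.

\begin{lemma}[Patching]\label{lem:patch}
Fix a chain $w$ and take a randomly shifted quadtree. For a non-root cube $C$, let $\tau_w(C)$ be the least length of a tree joining the center of $C$ to all points where $w$ meets the boundary of $C$. There is a random variable $X\ge0$ with $\E X=O(\eps|w|)$ such that every family $\mathcal C$ of non-root cubes satisfies
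\[
\sum_{C\in\mathcal C}\tau_w(C)\le O(\eps^{1-d})\sum_{C\in\mathcal C}\ell(C)+X.
\]
\end{lemma}

Consider a binary tree of height at most $h\ge2$. Its nodes have weights $b(\sigma)>0$ with $b(\sigma)=b(\sigma_1)+b(\sigma_2)$ for the children $\sigma_1,\sigma_2$, and payoffs with $|g(\sigma)|\le Bb(\sigma)$, where $B\ge1$. A \emph{policy} $\pi$ gives each node a stopping probability, equal to $1$ at leaves. Its value is
\[
V^\pi(\sigma)=\pi(\sigma)g(\sigma)+(1-\pi(\sigma))\big(V^\pi(\sigma_1)+V^\pi(\sigma_2)\big).
\]
Let $V^*$ be the optimal value, and let $A^\pi(\sigma)=(g(\sigma)-V^\pi(\sigma_1)-V^\pi(\sigma_2))/b(\sigma)$.

\begin{lemma}[Optimal stopping]\label{lem:stop}
Let $\zeta=1/(4B\sqrt n)$. Let $\pi_0$ have stopping odds $1/h$ at every internal node. Obtain $\pi_{t+1}$ by multiplying the odds at $\sigma$ by $\exp(\zeta\widetilde A_t(\sigma))$, where $|\widetilde A_t-A^{\pi_t}|\le\zeta$. Then for every $\sigma$,
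\[
\max_{t<n}V^{\pi_t}(\sigma)\ge V^*(\sigma)-O\big(Bn^{-1/2}\log h\big)\,b(\sigma).
\]
\end{lemma}

\section{Algorithm}

The algorithm has three parts. We first split the instance into pieces whose quadtree solutions have small density. We then show that thinned columns let us simulate any algorithm that works on each piece in few rounds. Last, we give such an algorithm, which improves the quadtree solution until it is nearly optimal.

\subsection{Splitting into Pieces}

Let $M=\eps^{-d}L^2$. We mark some cells as \emph{dense}, by any rule satisfying
\begin{equation}\label{eq:dense}
\mu(C)\ge2M\ell(C)\ \Longrightarrow\ C\text{ is dense}\ \Longrightarrow\ \mu(C)\ge M\ell(C)/2.
\end{equation}
Unit cells are never dense. A \emph{piece} is a component of the quadtree after the dense cells are removed. We name it by its top cell $R$. Its \emph{holes} are the maximal dense cells inside $R$.

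Join each point of $x$ to the center of its unit cell, and let that cell own the segment. Join the center of each odd cell to the center of its parent, and let the parent own the segment. The sum of these segments has boundary $x$. Let $y_0^R$ be the sum of those owned by cells of the piece $R$, and let $x_R=\partial y_0^R$. Thus $x_R$ consists of the points of $x$ in $R$ outside the holes, the centers of the odd holes, and the center of $R$ if $R$ is odd.

\begin{lemma}\label{lem:pieces}
We have $\E\mu=O(L)\OPT$ and $\sum_R|y_0^R|=O(\mu)$. Each $y_0^R$ has density $O(M)$. Moreover,
\[
\E\Big|\sum_R\|x_R\|-\OPT\Big|=O(\eps)\OPT.
\]
\end{lemma}
\begin{proof}
Let $y^*$ be an optimal matching. Every odd cell is left by an edge of $y^*$, and the grid of side $\ell$ cuts an edge $e$ with probability $O(|e|/\ell)$. This bounds $\E\mu$. The second claim is immediate. A cell $C$ receives length $O(L\ell(C))$ from segments owned by its ancestors. Segments of $y_0^R$ owned inside $C$ exist only if $C$ is not dense or contains $R$, and then have length $O(M\ell(C))$.

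By~\eqref{eq:dense}, the total side length $Z$ of the dense cells is at most $2L\mu/M$. Hence $\E Z=O(\eps^d)\OPT$. The segments owned by dense cells have length $O(Z)$, so $\OPT\le\sum_R\|x_R\|+O(Z)$.

Conversely, restrict $y^*$ to $R$ minus its holes. The boundary of this restriction differs from $x_R$ by one even set for each cube $C$ that is $R$ or a hole. This set consists of crossings of $y^*$ with the boundary of $C$, and possibly the center of $C$. It is empty for the root, and otherwise costs at most $\tau_{y^*}(C)$. All the non-root cubes involved are dense or have dense parents. Lemma~\ref{lem:patch} gives $\sum_R\|x_R\|\le\OPT+O(\eps^{1-d}Z+X)$.
\end{proof}

\subsection{Sampling Thinned Columns}

Fix a sufficiently large parameter $\Gamma\ge M$. A \emph{local algorithm} for a piece $R$ keeps data at every cell inside $R$, including the cells in holes. Initially a cell knows its parity and whether it is dense. In one \emph{round}, each cell $C$ obtains:
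\begin{enumerate}[label=(\roman*)]
\item the data of all $c\subseteq R$ with $\ell(c)\ge\ell(C)/\Gamma$ and $\dist(c,C)\le\Gamma\max\{\ell(c),\ell(C)\}$;
\item estimates of $\sum_{c\subseteq C}g(c)$ with additive error $\ell(C)/\Gamma$, for at most $e^\Gamma$ functions $g$ of density at most $\Gamma$, where each value $g(c)$ is known to $c$.
\end{enumerate}
It then performs an arbitrary computation, using fresh coins shared by all cells. The size of the data is unrestricted. In a \emph{valid execution}, the marking satisfies~\eqref{eq:dense} and all errors are within tolerance. The errors may depend on past coins but not on future ones.

A chain in the closure of $R$ is \emph{stored} if every unit cell knows its part of the chain. Parts on the upper faces of $R$ are given to the adjacent cells. The chain $y_0^R$ can be stored in one round.

\begin{theorem}\label{thm:sketch}
Suppose a local algorithm uses $T\le\Gamma$ rounds and stores a chain $y^R$ of density at most $\Gamma$ in each piece. There is an $\F_2$-linear sketch of $\Gamma^{O(T)}$ bits with the following property. Its output $\widehat V$ can be coupled with a valid execution so that, for $V=\sum_R|y^R|$,
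\[
\Pr\big\{|\widehat V-V|\le\sqrt{V\mu/\Gamma}\big\}\ge0.9.
\]
\end{theorem}

A \emph{cluster} from $C$ is formed by keeping $C$ and then keeping each child of a kept cell independently with probability $1/2$.

\begin{lemma}\label{lem:cluster}
Let $g$ have density at most $\Gamma$, and let $Y$ be the sum of $g(c)\ell(C)/\ell(c)$ over a cluster from $C$. Then $\E Y=\sum_{c\subseteq C}g(c)$ and $\E Y^2\le L\Gamma^2\ell(C)^2$.
\end{lemma}
\begin{proof}
The cell $c$ is kept with probability $\ell(c)/\ell(C)$. A pair $c,c'$ with lowest common ancestor $v$ contributes $g(c)g(c')\ell(C)/\ell(v)$ to $\E Y^2$. For fixed $c$ and $v$ we have $\sum_{c'\subseteq v}|g(c')|\le\Gamma\ell(v)$, and there are at most $L$ choices of $v$.
\end{proof}

\begin{algorithm}[t]
\caption{Sampling thinned columns, for a guess $G$ of $\mu$}\label{alg:sketch}
\begin{algorithmic}[1]
\State Let $p(c)=\min\{1,\Gamma^4\ell(c)/G\}$.
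\For{every cell $R$, independently}
\State Put $R$ in a seed set $S_R$ with probability $p(R)$.
\State Recursively add each child $c'$ of each $c\in S_R$ with probability $p(c')/p(c)$.
\State List the cells whose parities are needed to test whether $R$ is the top of a piece, and to simulate the local algorithm for $R$ at the cells of $S_R$.
\EndFor
\State Hash all listed cells into buckets with a pairwise independent function.
\State In each bucket, maintain the XOR of the (nonzero) names of its odd cells.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
To mark a cell $C$, sample each $c\subseteq C$ independently with probability $\ell(c)/\ell(C)$. Call $C$ dense if at least $M$ sampled cells are odd. To implement (ii), take a median of means over $\Gamma^{O(1)}$ fresh clusters from $C$, using the same clusters for all $g$. By Chernoff bounds, Lemma~\ref{lem:cluster} and a union bound, all marks and estimates are correct with probability $0.99$. Correcting any that are not defines the coupled valid execution.

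The Hamming weight of a binary vector can be estimated within a constant factor by an $\F_2$-linear sketch of polylogarithmic size~\cite{kor}. Apply this to the odd cells of each level. If $x=\emptyset$ we output $0$. Otherwise, with probability $0.99$ we get a power of two $G\in[\mu,8\mu]$. We run Algorithm~\ref{alg:sketch} for all $O(L)$ guesses and decode this one.

The list in Algorithm~\ref{alg:sketch} does not depend on the input. We claim that each cell $c$ is listed with probability at most $\Gamma^{O(T)}\ell(c)/G$. Fix $R$ and trace dependencies backwards from $S_R$. Suppose the current set is closed under taking ancestors within $R$, and contains each $c$ with probability at most $\beta\ell(c)$. Initially this holds with $\beta=\Gamma^4/G$. Going back one round preserves closure under ancestors. We bound the two ways of adding a cell $c$.
\begin{itemize}
\item If $c$ is read through (i), then by closure it is read by a current cell of side between $\ell(c)$ and $\Gamma\ell(c)$. There are $\Gamma^{O(1)}$ possible such cells.
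\item It is read through (ii) with probability at most $\sum_{C\supseteq c}\beta\ell(C)\cdot\Gamma^{O(1)}\ell(c)/\ell(C)$, since different rounds use independent clusters.
\end{itemize}
So each round multiplies $\beta$ by $\Gamma^{O(1)}$. The marking tests, including the one at the parent of $R$, cost another factor $O(L)$. Summing over $R$ costs $O(L)$ again. This proves the claim.

The expected number of listed odd cells is thus $\Gamma^{O(T)}\mu/G=\Gamma^{O(T)}$. With $\Gamma^{O(T)}$ buckets, no two of them collide with probability $0.98$. We then know all listed parities, and output
\[
\widehat V=\sum_{R\text{ a piece}}\ \sum_{u\in S_R,\ \ell(u)=1}|y^R\cap u|/p(u).
\]
The seeds are independent of the execution, so for the valid execution this sum has conditional mean $V$. A pair $u,u'$ with lowest common ancestor $v$ contributes $|y^R\cap u||y^R\cap u'|(1/p(v)-1)$ to its variance. Since $1/p(v)-1\le G/(\Gamma^4\ell(v))$, the variance is at most $LGV/\Gamma^3\le8\mu V/\Gamma^2$. Chebyshev's inequality finishes the proof.
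\end{proof}

\subsection{Local Search}

Fix a piece $R$ and a stored chain $y$ with $\partial y=x_R$. We describe one improvement step. All chains stay in the closure of $R$. We assume that $\Gamma$ is large compared with the density of $y$ and with every other parameter. No other parameter depends on $\Gamma$ or on that density.

Take a randomly shifted quadtree of boxes whose root has side $2\ell(R)$ and contains $R$. Each box is covered by $2^d$ cells of its own size, so rounds can be carried out on boxes too. We will \emph{cut} some boxes, including the root. The \emph{region} of a cut box $S$ is $S$ minus all smaller cut boxes. The \emph{group} $y_S$ is the part of $y$ in that region. A box \emph{belongs} to the smallest cut box containing it.

\begin{lemma}\label{lem:groups}
In $O(\log L)$ rounds we can cut boxes so that:
\begin{enumerate}[label=(\alph*)]
\item the non-root cut boxes have expected total side length $O(\eps^d|y|)$;
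\item if $\ell(S)>1$, then $|y_S\cap B(w,s)|=O(\theta s)$ for all $w$ and all $s\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{load} $a(C)$ is the length of $y\cap C$ outside the cut boxes contained in $C$. It is zero if $C$ is cut, and it never increases. We perform $\lceil\log_2L\rceil$ stages. In a stage, call $C$ \emph{heavy} if its estimated load is at least $\theta\ell(C)$. Let $f(C)$ be the part of its load outside smaller heavy boxes. Using estimates of $f$ and $a$, cut each heavy box independently, with a probability between $f(C)/a(C)$ and $f(C)/a(C)+1/L$.

Heavy boxes have $a(C)\ge\theta\ell(C)/2$, and the parts counted by $f$ are disjoint. The expected side length cut in a stage is therefore at most
\[
\frac2\theta\sum_{C\text{ heavy}}\big(f(C)+a(C)/L\big)\le4|y|/\theta.
\]
The load of a heavy box is at least halved in expectation. Indeed, by induction from the bottom, its expected new load is at most
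\[
\Big(1-\frac fa\Big)\Big(f+\frac{a-f}2\Big)=\frac{a^2-f^2}{2a}\le\frac a2.
\]
So $\E[a(C)\mathbf 1\{a(C)\ge2\theta\ell(C)\}]$ halves in every stage, and ends at most $|y\cap C|/L$.

Finally, cut the root and every box whose estimated load is at least $3\theta\ell(C)$. The latter have expected total side length at most $|y|/\theta$. This proves (a). Every box now has load at most $4\theta\ell(C)$. For $\ell(S)>1$, the length $|y_S|$ is the sum of the loads of the children of $S$. This proves (b).
\end{proof}

The next notion is used only in the analysis. A \emph{loop} of $S$ is a unit-speed polygonal path $\gamma$ on $[0,\lambda]$ in the closure of $S\cap R$, closed by the chord between its ends. It comes with a set $E\subseteq[0,\lambda]$ of \emph{marked} parameters, which $\gamma$ maps into $y_S$ injectively up to a finite set. Its \emph{gain} is $2|E|-\lambda-|\gamma(0)-\gamma(\lambda)|$. If $\lambda>1$ we require
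\begin{equation}\label{eq:chord}
|\gamma(0)-\gamma(\lambda)|=\eps\lambda,\qquad |\gamma(t)-\gamma(t')|\ge\eps|t-t'|\quad\text{whenever }|t-t'|\ge1.
\end{equation}
A loop is \emph{good} if its gain is at least $5\eps\lambda$.

\begin{lemma}\label{lem:loops}
There is a family of good loops whose marked parts are disjoint in $y$, with expected total gain at least $(1-O(\eps))|y|-\|x_R\|$.
\end{lemma}
\begin{proof}
Let $y^*$ be optimal for $x_R$ and let $z=y+y^*$. Then $\partial z=\emptyset$, $|z|\le2|y|$ and $2|z\cap y|-|z|=|y|-\|x_R\|$. Mark $z\cap y$. Restrict $z$ to each region. Close up these restrictions by adding, for each cut box $C$, two unmarked copies of an optimal matching of $\partial(z\cap C)$, one for each side of $C$. By Lemmas~\ref{lem:patch} and~\ref{lem:groups}, the expected added length is $O(\eps|y|)$. Decompose the result into closed curves.

A closed curve of length less than $1$ is a loop. View any other as a path from a base point to itself. Among its subarcs of length at least $1$ whose chord is at most $\eps$ times their length, take a shortest. One exists by compactness. By minimality and continuity it is a loop. Replace it by its unmarked chord and repeat. Each repetition removes length at least $1/2$, so the process ends.

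The added chords have at most $2\eps$ times the initial length of the curves. Discarding the loops that are not good also loses only $O(\eps)$ times that length.
\end{proof}

The following theorem is the main technical step. Its proof is in Appendix~\ref{app:search}. The \emph{gain} of a closed curve $\omega$ for the group $y_S$ is $2|y_S\cap\omega|$ minus the length of $\omega$.

\begin{theorem}\label{thm:search}
There are $H=O(\eps^{-2})$ and $Q=\theta^{O(1)}L$ for which the following holds. For a box $c$, let $B_c$ be the ball of radius $H\ell(c)$ about its center. In $\theta^{O(1)}$ rounds, every box $c$ with $\ell(c)\ge Q$ that meets $R$ can compute a number $W(c)$ and a distribution on closed curves in $B_c$ such that:
\begin{enumerate}[label=(\alph*)]
\item if $c$ belongs to $S$, the expected gain of the curve for $y_S$ is at least $W(c)$;
\item all these curves lie in the closure of $R$ and have moderate density, and a sample from every distribution can be stored in $O(1)$ rounds;
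\item every good loop of $S$ with $\lambda>Q^2$ lies in $B_c$ for some $c$ belonging to $S$ with $\Pr\{W(c)\ge\eps\ell(c)\}\ge1/2$.
\end{enumerate}
\end{theorem}

Call $c$ \emph{promising} if $W(c)\ge\eps\ell(c)$. Call a promising box $c$ \emph{maximal} if $B_c$ does not meet $B_{c'}$ for any larger promising box $c'$ that belongs to the same cut box. Color the boxes of each size by their grid coordinates modulo $\lceil3H\rceil$. Algorithm~\ref{alg:step} is one step of the local search.

\begin{algorithm}[t]
\caption{One improvement step}\label{alg:step}
\begin{algorithmic}[1]
\State Form groups by Lemma~\ref{lem:groups}, and toss a fair coin.
\If{heads}
\State Take a fresh randomly shifted grid of side $Q^3$.
\State In each of its cubes $C$, replace $y\cap C$ by an optimal matching of $\partial(y\cap C)$.
\Else
\State Run the algorithm of Theorem~\ref{thm:search} and choose a uniformly random color.
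\State For each maximal box of that color, sample its curve and add it to $y$.
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:step}
Algorithm~\ref{alg:step} takes $\theta^{O(1)}$ rounds and stores a chain $y'$ with $\partial y'=x_R$. The density grows by at most a moderate factor. For some $\alpha\ge\theta^{-O(1)}$,
\[
\E|y'|\le|y|-\alpha\big((1-O(\eps))|y|-\|x_R\|\big).
\]
\end{lemma}
\begin{proof}
Fix the groups and the loops of Lemma~\ref{lem:loops}. Adding closed curves that cover disjoint parts of $y$ shortens $y$ by at least twice the covered length minus the length of the curves. On heads, each loop with $\lambda\le Q^2$ lies in a single cube with probability at least $1/2$. So the expected improvement is at least half the total gain of these loops.

Now consider tails. Selected boxes that belong to the same cut box have disjoint balls, and different groups are disjoint. Hence the expected improvement is at least $\eps(4H)^{-d}\E\sum_{c\text{ maximal}}\ell(c)$. From any promising box $c$, pass repeatedly to a larger promising box of the same group whose ball meets the current one. Sides at least double, so we end at a maximal box $c^*$ with $B_c\subseteq5B_{c^*}$. The gain of a loop is at most its marked length. By Lemma~\ref{lem:groups}(b), the loops lying in balls of promising boxes of their own groups have total gain $O(\theta H)\sum_{c\text{ maximal}}\ell(c)$. By Theorem~\ref{thm:search}(c), these carry in expectation at least half the gain of the loops with $\lambda>Q^2$. This proves the inequality.

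On heads the density grows by a factor $O(Q^3)$. On tails, fix a cell $C$. Only $O(H^dL)$ larger boxes have balls meeting $C$, and each adds a curve of moderate density. Each selected box $c$ has $|y_S\cap B_c|\ge\eps\ell(c)/2$, and these parts of $y$ are disjoint. So the remaining selected boxes whose balls meet $C$ have total side length $O(H/\eps)\ell(C)$ times the density of $y$. Each adds length at most a moderate multiple of its side. Taking all density bounds to be at least $1$, the claim follows.
\end{proof}

We can now prove our main theorem.

\begin{theorem}\label{thm:main}
For every fixed $d$ there is a one-pass algorithm for dynamic geometric streams that, with probability at least $2/3$, estimates the cost of a minimum-weight perfect matching within a factor $1\pm\eps$. It maintains an $\F_2$-linear sketch and uses $\exp((\eps^{-1}\log\log\Delta)^{O(1)})$ bits.
\end{theorem}
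\begin{proof}
In each piece, start from $y_0^R$ and run Algorithm~\ref{alg:step} for $O(\alpha^{-1}\log(L/\eps))=\theta^{O(1)}$ steps. This takes $T=\theta^{O(1)}$ rounds. All densities stay moderate, so a moderate $\Gamma$ suffices, and $\Gamma^{O(T)}$ is moderate. By Lemma~\ref{lem:step}, given the pieces, the final chains satisfy
\[
|y^R|\ge\|x_R\|,\qquad \E|y^R|\le(1+O(\eps))\|x_R\|+(\eps/L)|y_0^R|.
\]
Lemma~\ref{lem:pieces} then gives $\E|V-\OPT|=O(\eps)\OPT$. So with probability $0.95$ we have $V=(1\pm O(\eps))\OPT$ and $\mu=O(L)\OPT$. Since $\Gamma\ge L/\eps^2$, Theorem~\ref{thm:sketch} gives $\widehat V=(1\pm O(\eps))\OPT$ with probability $0.85$. Rescale $\eps$.

It remains to account for the coins, which we do by Newman's argument~\cite{newman}. The output depends only on the coins and on $x$, and there are at most $2^{\Delta^d}$ sets $x$. By a Chernoff bound and a union bound, there is a fixed list of $O(\Delta^d)$ coin sequences such that, for every $x$, at least $2/3$ of them succeed. The algorithm stores a random index into this list, using $O(\log\Delta)$ bits.
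\end{proof}

\section{Application to Matching with Outliers}\label{sec:outliers}

Let $\OPT_m$ be the least cost of a matching of $P$ that leaves at most $m\ge1$ points unmatched. Here $|P|$ may be odd.

\begin{corollary}
In one pass and $m\exp((\eps^{-1}\log\log\Delta)^{O(1)})$ bits, one can estimate $\OPT_m$ within a factor $1\pm\eps$ with probability at least $2/3$.
\end{corollary}
\begin{proof}
We claim that $\OPT_m=\min\|x+U\|$, over sets $U$ of at most $m$ grid points with $|x+U|$ even. Taking $U$ to be the unmatched points modulo $2$ gives one inequality. For the other, match the multiset $P\cup U$ optimally and delete the edges that use $U$. By linearity, the sketch of $x+U$ can be computed from that of $x$. There are $\Delta^{O(m)}$ sets $U$, so the median of $O(m\log\Delta)$ independent sketches is accurate for all of them at once.
\end{proof}

\appendix

\section{Omitted Proofs of Useful Inequalities}\label{app:ineq}

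\subsection{Proof of Lemma~\ref{lem:patch}}
\begin{proof}
In expectation, $w$ has $O(|w|)$ crossings with the hyperplanes of the unit grid. Almost surely they are transversal and each lies on only one hyperplane. Condition on the shift modulo $1$, which fixes the crossings, and order them. Extend the quadtree below side $1$. It induces a hierarchy of $(d-1)$-dimensional cubes on each hyperplane.

For a crossing $a$, let $s(a)$ be the side of the smallest induced cube containing $a$ and an earlier crossing of the same hyperplane, if there is one. Link $a$ to that crossing, at cost $O(s(a))$. In a facet of side $\ell$, the links with $s(a)\le\eps\ell$ leave at most $\eps^{1-d}$ components. Join each component to the center of the cube at cost $O(\ell)$.

Let $X$ be the cost of the links used, summed over all non-root cubes. The value $s(a)$ depends only on the shift in directions parallel to its hyperplane. That hyperplane belongs to the grid of side $\ell$ with probability $1/\ell$, independently of $s(a)$. So the link of $a$ contributes $\sum_{\ell\ge s(a)/\eps}O(s(a)/\ell)=O(\eps)$ to $\E X$.
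\end{proof}

\subsection{Proof of Lemma~\ref{lem:stop}}
\begin{proof}
Fix an optimal deterministic policy from $\sigma$. All sums are over the internal nodes that it visits. At such a node, let $q_t$ be the probability that $\pi_t$ takes the other action. Put $a_t=A^{\pi_t}$ if the optimal action is to stop, and $a_t=-A^{\pi_t}$ otherwise. Define $\tilde a_t$ from $\widetilde A_t$ in the same way. Telescoping down the tree gives
\[
\mathrm{gap}_t:=V^*(\sigma)-V^{\pi_t}(\sigma)=\sum bq_ta_t.
\]
Let $\Phi_t=-\sum b\ln(1-q_t)$, so that $\Phi_t\ge\sum bq_t$. Each level has weight at most $b(\sigma)$, and so do the stopping nodes together. Hence $\Phi_0\le(1+\ln(h+1))b(\sigma)$. Since $|\tilde a_t|\le3B$ and $3B\zeta\le1$,
\[
\Phi_{t+1}-\Phi_t=\sum b\ln\big(1+q_t(e^{-\zeta\tilde a_t}-1)\big)\le-\zeta\,\mathrm{gap}_t+10B^2\zeta^2\Phi_t.
\]
We have $10B^2\zeta^2\le1/n$ and $\mathrm{gap}_t\ge0$, so $\Phi_t\le e\Phi_0$ for $t\le n$. Summing gives $\zeta\sum_{t<n}\mathrm{gap}_t\le(1+e)\Phi_0$, which proves the lemma.
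\end{proof}

\section{Proof of Theorem~\ref{thm:search}}\label{app:search}

Fix a cut box $S$ with $\ell(S)>1$, and let $\nu$ be length measure on $y_S$. All groups are treated in parallel. Set
\[
k=100/\eps,\qquad\delta=10^{-6}\eps^2,\qquad\eta=\eps/(4k),\qquad D=K^2,\qquad Q=K^2L,
\]
where the integer $K=\theta^{O(1)}$ is sufficiently large.

\subsection{Nodes and Strategies}

A \emph{node} consists of distinct integer points $p,q$ in the closure of $R$, a unit vector $u$, and a \emph{territory} $U\subseteq\R^d$. Its task is to draw a path from $p$ to $q$. Its \emph{size} is $r=|p-q|$. It is \emph{fresh} if $u=(q-p)/r$. When $r>Q$, let $s$ be the power of two in $[r/Q,2r/Q)$. There are four moves, all confined to the closure of $R$.

\begin{description}
\item[Chord.] Draw the segment $pq$, with score $-r$.
\item[Finish] (if $r\le Q$). Draw a polygonal path $\omega$ of length at most $kr$, with score $2\nu(\omega\cap U)$ minus its length. We fix one whose score is within $r/Q$ of the supremum.
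\item[Deviate] (if $r>Q$). Choose integer points $p=p_0,\dots,p_k=q$ with consecutive distances in $[r/k^2,r/2]$. Assign each cell of side $s$ within distance $kr$ of $p$ to one of the $k$ consecutive pairs. Each pair becomes a fresh node, whose territory is the part of $U$ in its cells.
\item[Default] (if $r>Q$). Consider the cells of side $s$ whose lowest corner is within $r/10$ of $(p+q)/2$. Take estimates $0\le\tilde\nu(c)\le\nu(c)$ with error at most $s/Q^d$. Choose a cell with probability proportional to $\tilde\nu$, and let $m$ be its lowest corner. Create nodes $(p,m)$ and $(m,q)$ with the same $u$. Divide $U$ between them by the hyperplane through $m$ orthogonal to $u$.
\end{description}

The point $m$ is sampled once for each node, independently, and is then fixed. The default move is available only if some estimate is positive and both $m-p$ and $q-m$ make an angle of at most $60^\circ$ with $u$.

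A \emph{start node} is a fresh node with territory $\R^d$. A \emph{strategy} chooses moves recursively, and its score is the sum of the scores at its leaves. The leaves have disjoint territories. So the score is at most twice the $\nu$-measure of the resulting path, minus its length. A \emph{run} begins at the initial node or at a child of a deviation, and continues through default moves.

Sizes shrink by a factor of at most $0.6$ at each move, so the depth is $O(L)$. By induction, the path drawn from a node stays in $B(p,3kr)$. Each node reachable from a start node is described by $S$, the start node and $O(L)$ moves. There are $\exp((QL)^{O(1)})\le e^\Gamma$ such descriptions. Within a run, the weights $b=\langle q-p,u\rangle$ are additive and satisfy $b\le r\le2b$. Incomparable nodes of a run project onto non-overlapping intervals in direction $u$.

\begin{lemma}\label{lem:density}
A strategy with at most $D$ deviations on each branch draws a path of density at most $Q(kL)^{O(D)}$.
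\end{lemma}
\begin{proof}
Let $\varrho_i\ge kQ$ be such that strategies with at most $i$ deviations per branch put length at most $\varrho_ia$ in each ball of radius $a\ge1$. Put $\varrho_{-1}=kQ$. Fix a ball, and consider the nodes that end the first run and whose paths meet it. By projecting in direction $u$, those of size at most $a$ have total size $O(ka)$. There are $O(k)$ larger ones at each dyadic scale. Hence we may take $\varrho_i=k^{O(1)}L\varrho_{i-1}$.
\end{proof}

\subsection{Finding a Nearly Best Strategy}

For a strategy $\mathcal S$, let $r(\mathcal S)$ be the total size of the nodes that begin its runs. Let $\xi=\eps/(4(D+1))$.

\begin{lemma}\label{lem:values}
In $\theta^{O(1)}$ rounds we can compute, for every fresh node $\sigma$ and every $0\le i\le D$, a number $W_i(\sigma)$ and a randomized strategy with at most $i$ deviations per branch. Its expected score is at least $W_i(\sigma)$. Every strategy $\mathcal S$ from $\sigma$ with at most $i$ deviations per branch has score at most $W_i(\sigma)+\xi r(\mathcal S)$.
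\end{lemma}
\begin{proof}
Keep the data of a node at a cell that touches $p$ and has side comparable to $r$. We use induction on $i$. For any node, let $g_i$ be the best of the following, among those available: the chord score, the finish score, and, if $i\ge1$, the sum of $W_{i-1}$ over the children of a deviation. This takes one round. We have $-r\le g_i\le2\nu(B(p,3kr))$. So $|g_i|\le Bb$ with $B=O(k\theta)$, by Lemma~\ref{lem:groups}(b).

Deciding where to end a run is now the problem of Lemma~\ref{lem:stop} on the tree of default moves, with $h=O(L)$. The value $V^{\pi_t}(\sigma)$ is the sum, over default descendants $\sigma'$, of $g_i(\sigma')$ times the probability of stopping at $\sigma'$. The cell holding $\sigma'$ can compute this term by operation (i), because each ancestor of $\sigma'$ lies within a constant multiple of its own size from $\sigma'$. By the projection property, these terms form a function of density $O(BL)$. It is supported in $O(1)$ cells of side comparable to the size of $\sigma$. Operation (ii) therefore estimates $V^{\pi_t}(\sigma)$ within $O(b(\sigma)/\Gamma)$, for all $\sigma$ at once.

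Thus each policy update takes $O(1)$ rounds. Perform $n=O((B\log L/\xi)^2)=\theta^{O(1)}$ updates. Each fresh node chooses the $t$ with the best estimated value and uses $\pi_t$ on its run. Let $W_i(\sigma)$ be that estimate minus the error bound. Then
\[
V^*(\sigma)-\xi b(\sigma)\le W_i(\sigma)\le V^{\pi_t}(\sigma).
\]
Both claims follow by induction.
\end{proof}

\subsection{Tracing a Loop}

\begin{lemma}\label{lem:trace}
Let $(\gamma,E)$ be a loop of $S$ with $\lambda>Q^2$. Consider the start node whose points are nearest integer points to $\gamma(0)$ and $\gamma(\lambda)$. With probability at least $1/2$ over the default points, it has a strategy $\mathcal S$ with at most $D$ deviations per branch, with $r(\mathcal S)\le2(D+1)\lambda$, and with score at least $2|E|-\lambda-3\eps\lambda$.
\end{lemma}
\begin{proof}
Write $\lesssim$ for inequality up to a factor $\theta^{O(1)}$ that does not depend on $K$, $D$ or $Q$. Let $\phi(w)$ be the distance from $w$ to $\gamma([0,\lambda])$.

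\paragraph{Exceptional intervals.} Extend $\gamma$ by constants outside $[0,\lambda]$. Let $J_0$ be the smallest dyadic interval containing $[0,\lambda]$. For dyadic $J\subseteq J_0$, let $v_J$ be the mean of $\gamma'$ on $J$. Let $\cB_1$ contain those $J$ for which
\[
|\gamma(t')-\gamma(t)-v_J(t'-t)|>\delta|J|\quad\text{for some }t,t'\in3J.
\]
On such a $3J$, no affine map is uniformly within $\delta|J|/8$ of $\gamma$. By Lemma~\ref{lem:dor}, the intervals of $\cB_1$ have total length $O(\lambda/\delta^2)$.

Form $\cB_2$ by starting with $J_0$ and, for each added $J$, adding the maximal dyadic $J'\subset J$ with $|v_{J'}-v_J|>\delta$. By orthogonality of martingale differences, these also have total length $O(\lambda/\delta^2)$. With $\cB=\cB_1\cup\cB_2$ we get
\begin{equation}\label{eq:pack}
\sum_{J\in\cB}|J|\lesssim\lambda.
\end{equation}

\paragraph{The strategy.} Each node will have a parameter interval $I=[a,a']$, initially $[0,\lambda]$. The \emph{errors} of its endpoints are $|p-\gamma(a)|$ and $|q-\gamma(a')|$. Apply the first rule that fits.
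\begin{enumerate}
\item If an error exceeds $\delta|I|$, or $D$ deviations have occurred on this branch, draw the chord.
\item If $r\le Q$, finish.
\item If $|E\cap I|\le\eps|I|$, draw the chord.
\item If some $J\in\cB$ meets $I$ and has $|I|/K\le|J|\le K|I|$, deviate.
\item If the estimates $\tilde\nu$ of the default move sum to less than $\eta r$, deviate.
\item If $\phi(m)>r/K$, deviate.
\item Make the default move. Split $I$ at the parameter $t_m$ of a point of $\gamma$ nearest to $m$.
\end{enumerate}
To deviate, split $I$ into $k$ equal parts and round the images of the new breakpoints to integer points. Assign each cell met by $\gamma(I)$ to a part that meets it.

A node that passes rule 1 has $\eps|I|/2\le r\le2|I|$, by~\eqref{eq:chord}. Here $|I|\ge1$ always holds, since each child interval is at least a $1/k$ fraction of an interval of length at least $Q/2$. It follows from~\eqref{eq:chord} and the choice of $k$ and $\delta$ that the deviations are legal. Under rule 2, following $\gamma(I)$ with connectors to $p$ and $q$ is an admissible path.

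We next check rule 7. Suppose a node passes rule 4, and let $I_0$ be the first interval of its run. For $t\in I$, let $\rho_I(t)$ be the length of the largest $J\in\cB$ with $t\in J$ and $|J|<|I|/K$, or $0$ if there is none. All earlier nodes of the run passed rule 4. Inductively, each kept between $1/4$ and $3/4$ of its parent's interval. So no member of $\cB$ containing $t$ has length in $(\rho_I(t),K|I_0|]$.

The dyadic intervals containing $t$ in this range have a common nearest ancestor in $\cB_2$. Let $v$ be the mean of $\gamma'$ on that ancestor. Using the dyadic $J\ni t$ with $|t'-t|\le|J|<2|t'-t|$, we obtain
\begin{equation}\label{eq:flat}
|\gamma(t')-\gamma(t)-v(t'-t)|\le3\delta|t'-t|\qquad\text{if }2\rho_I(t)\le|t'-t|\le K|I_0|/2.
\end{equation}
For closer $t'$ the left side is at most $4|I|/K\le\delta|I|$. Consequently $|q-p-v|I||\le7\delta|I|$, and the same holds for the first node of the run. Hence $|v|\ge\eps/2$, and $u$, $v$ and $q-p$ are within angle $O(\eps)$ of each other. Also, $\gamma$ is within $r/1000$ of an affine map of velocity $v$ on $|t'-t|\le3|I|/\eps$. This has three consequences.
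\begin{enumerate}[label=(\Alph*)]
\item The middle twentieth of $I$ is mapped into the cells considered by the default move.
\item The parameter $t_m$ lies in the middle half of $I$. Indeed, $\gamma(t_m)$ is within $0.21r$ of $(p+q)/2$. By~\eqref{eq:chord}, $t_m$ is then within $2|I|/\eps$ of the center of $I$, where the affine approximation applies. The angle condition also holds, since $m$ is within $r/10$ of $(p+q)/2$.
\item If $t,t'\in I$ and $|t'-t|\ge2\rho_I(t)$, then $\langle\gamma(t')-\gamma(t),u\rangle$ has the sign of $t'-t$ and absolute value at least $\eps|t'-t|/4$.
\end{enumerate}

So the strategy is well defined, and intervals shrink by a factor of at most $3/4$ at every move. The total length of all intervals is $O(L\lambda)$. The children of a deviating node have total size at most $2|I|$, and each parameter lies in at most $D$ deviating intervals. This gives the bound on $r(\mathcal S)$.

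\paragraph{Two counting facts.} Condition on reaching a node that passes rule 5. Its point $m$ is independent of this event, and comes from a cell $c$ with probability at most $\nu(c)/(\eta r)$. Thus for $\psi\ge0$,
\begin{equation}\label{eq:sample}
\E\psi(m)\le\frac1{\eta r}\int_{B((p+q)/2,\,r)}\psi(\hat w)\,d\nu(w),
\end{equation}
where $\hat w$ is the lowest corner of the cell of side $s$ containing $w$. Note that $|w-\hat w|=O(r/Q)$.

Second, fix $w$ and a dyadic range of sizes. Only $O(1/\eps)$ such nodes in that range have $w$ in their ball. Indeed, by~\eqref{eq:chord} their intervals lie in one interval of length $O(r/\eps)$, have length $\Omega(r)$, and overlap boundedly. All these balls lie within distance $O(\lambda)$ of $\gamma(0)$, so their union has $\nu$-measure $O(\theta\lambda)$.

\paragraph{Deviations.} Each $J\in\cB$ triggers rule 4 on intervals of total length $O(K|J|)$. By~\eqref{eq:pack}, these have total length $\lesssim K\lambda$.

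Under rule 5, (A) shows that the middle twentieth of $I$ has marked length at most $2\eta r\le\eps|I|/k$. One child interval lies inside it, and that child is a leaf by rules 1--3. Leaves have disjoint intervals, so rule 5 applies to total length at most $k\lambda$.

For rule 6, a point $w$ contributes to~\eqref{eq:sample} only if $r/(2K)\le\phi(w)\le2r$. This allows $O(\log K)$ dyadic ranges of $r$. Since $|I|/(\eta r)\lesssim1$, the expected total length is $\lesssim\lambda\log K$. Altogether,
\begin{equation}\label{eq:dev}
\E\sum_{\text{deviations}}|I|\lesssim K\lambda.
\end{equation}

\paragraph{Errors.} Let $Z$ be the sum of the errors of all vertices. A default vertex has error $\phi(m)\le r/K$. In~\eqref{eq:sample}, a point $w$ contributes at most $(\phi(w)+O(r/Q))/(\eta r)$ to this error, and only if $r\ge K\phi(w)/2$. The sum over nodes is $\lesssim1/K+L/Q$. Each deviation adds error at most $k\sqrt d\lesssim r/Q$, and the two initial errors are $O(1)$. Therefore
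\begin{equation}\label{eq:err}
\E Z\lesssim\lambda(1/K+L/Q).
\end{equation}

\paragraph{Territories.} Say that $t\in I$ is \emph{lost} at a move if the move assigns $\gamma(t)$ to a child whose interval does not contain $t$. At a deviation,~\eqref{eq:chord} shows that $t$ must be within $O(s/\eps)$ of a breakpoint. These losses have total measure $\lesssim\lambda L/Q$.

At a default move, (C) shows that a lost $t$ satisfies
\[
|t-t_m|\le4\phi(m)/\eps\qquad\text{or}\qquad|m-\gamma(t)|\le3\rho_I(t).
\]
Indeed, if the first inequality fails and $t$ is lost, then $|t-t_m|<2\rho_I(t)$ and hence $\phi(m)\le\rho_I(t)$. The first case has total measure $O(Z/\eps)$. By~\eqref{eq:sample} and Lemma~\ref{lem:groups}(b), the second has probability $\lesssim\rho_I(t)/|I|+1/Q$. For fixed $t$ and $J\in\cB$ containing $t$, the sum of $|J|/|I|$ over nodes with $t\in I$ and $|I|\ge K|J|$ is $O(1/K)$. Integrate over $t$ and use~\eqref{eq:pack} and~\eqref{eq:err}. The expected measure of all lost parameters is $\lesssim\lambda(1/K+L/Q)$.

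\paragraph{The score.} Compare each finish move with the path that follows $\gamma(I)$. This costs $O((\lambda+Z)/Q)$ in total, and the compared path has total length at most $\lambda+2Z$. It collects every marked parameter that is not lost and does not end under rule 1 or rule 3.

Rule 3 discards marked length at most $\eps\lambda$. Each vertex is an endpoint of at most two leaves, so the intervals stopped for a large error have total length at most $2Z/\delta$. By~\eqref{eq:dev}, those stopped after $D$ deviations have expected total length $\lesssim K\lambda/D$. The score is therefore at least $2|E|-\lambda-2\eps\lambda-Y$, where $Y\ge0$ and
\[
\E Y\lesssim\lambda(1/K+L/Q+K/D)\lesssim\lambda/K.
\]
Choose $K=\theta^{O(1)}$ so that $\E Y\le\eps\lambda/2$, and apply Markov's inequality.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
A box $c$ belonging to $S$ considers all start nodes for $S$ with $|p-q|\ge\ell(c)/2$ and with $p,q$ within distance $3\sqrt d\,\ell(c)/\eps$ of $c$. Let $W(c)$ be the maximum of $W_D(\sigma)-|p-q|$ over these nodes. The curve of $c$ is the path given by Lemma~\ref{lem:values} for a maximizer, closed by the segment $qp$. It lies in $B_c$ for some $H=O(k/\eps)$. This proves (a).

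The density bound in (b) is Lemma~\ref{lem:density}. To store a sample, toss the stopping coins at the nodes. By operation (i), a unit cell reads the choices at every node whose ball $B(p,3kr)$ meets it. These choices determine its part of the curve.

For (c), take a good loop of $S$ with $\lambda>Q^2$. By~\eqref{eq:chord}, $\eps\lambda\le\sqrt d\,\ell(S)$. Let $c$ be a box containing a marked point of the loop, with side in $(\eps\lambda/(2\sqrt d),\eps\lambda/\sqrt d]$. Then $c$ belongs to $S$, $\ell(c)\ge Q$, the loop lies in $B_c$, and $c$ considers the start node of Lemma~\ref{lem:trace}. By Lemmas~\ref{lem:values} and~\ref{lem:trace}, with probability at least $1/2$,
\[
W(c)\ge5\eps\lambda-3\eps\lambda-2(D+1)\xi\lambda-2\sqrt d\ge\eps\lambda\ge\eps\ell(c).\qedhere
\]
\end{proof}

\end{document}
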